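\documentclass[12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\Ml}{\overline{\mathcal M}{}^{\mathrm{link}}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\h}{\mathfrak h}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title{Open $r$-spin theory in all genera: orientation and virtual class}
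\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Witten complex is canonically oriented relative to the moduli space of stable graded $r$-spin surfaces with boundary, in every genus and for all twists, and we compute the behavior of the orientation at every type of node. For general $r$ this was known for disks, and for cylinders away from the locus where the rank of the Witten bundle jumps. We then construct a virtual class in every genus for the open $r$-spin theory with the maximal number $\lfloor r/2\rfloor$ of boundary states, and so define its intersection numbers.
\end{abstract}

\maketitle

\section{Introduction}

Fix $r\ge2$. Witten's $r$-spin theory \cite{Wit} concerns curves $C$ with an $r$th root $S$ of a twisted canonical bundle. In genus zero, the spaces $H^0(C,J)$, where $J=\omega_C\otimes S^{-1}$, form a vector bundle, and one integrates against its Euler class. In higher genus they are only part of a two-term complex, and a virtual class takes the place of the Euler class \cite{PV,Chi,Moc}.

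For surfaces with boundary, the moduli space and the complex are real, so orientation is the first problem. Following work of Pandharipande, Solomon and Tessler \cite{PST,Tes}, which corresponds to $r=2$, Buryak, Clader and Tessler \cite{BCT1} introduced graded $r$-spin disks with boundary twists $r-2$. Their main theorem is that the Witten bundle is canonically oriented relative to the moduli space. Tessler and Zhao \cite{TZ1} constructed the moduli spaces for all genera and twists. They extended the orientation theorem to disks with other boundary twists, and to cylinders outside the dimension-jump locus. Intersection numbers have been defined in genus zero \cite{BCT2,TZ2} and, for boundary twists $r-2$, in genus one \cite{TZ3}. The introduction of \cite{TZ3} lists higher genus as open and points to the absence of a virtual class.

\subsection{The orientation}

Let $\M$ be a moduli space of stable graded $r$-spin surfaces, and let $\cW=(R\pi_*J)_+$ be the conjugation-invariant part of the derived pushforward of $J$.

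\begin{thm}\label{thm:A}
In every genus and for all twists, $T\M\oplus\cW$ has a canonical orientation over the whole of $\M$, once the illegal boundary markings (if any) are ordered. It is compatible with normalization at all nodes, separating or not. For disks with legal boundary markings of twist $r-2$, it is the orientation of \cite{BCT1}.
\end{thm}

Theorem \ref{thm:or} and Corollary \ref{cor:BCT} give the precise statement. The idea is as follows. The grading flips at each legal marking, and so does the boundary orientation, viewed as an orientation of the logarithmic tangent bundle $T$. Hence there is a meromorphic map $T\to J$ that is positive along the boundary. Its cokernel is a complex vector space, and this orients $T\M\oplus\cW$. In contrast with genus zero, $\M$ itself need not be orientable (Remark \ref{rmk:nonor}).

\subsection{The virtual class}

In genus zero, \cite{TZ2} constructs one theory for each level $0\le\h\le\lfloor(r-2)/2\rfloor$, by gluing moduli spaces through point insertion. We work at the top level, where all legal twists are allowed. In Section \ref{sec:glue} we form a compact glued space $\cY=\cY_{g,\vec b,\vec a}$ for surfaces with $k$ legal boundary markings of twists $b_j$ and $l$ internal markings of twists $a_i$. The dimension of $\cY$ and the virtual rank of $\cW$ are
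\begin{equation}\label{eq:de}
d=3g-3+k+2l,\qquad e=\frac{2\sum a_i+\sum b_j+(g-1)(r-2)}{r}.
\end{equation}

\begin{thm}\label{thm:B}
For all $r\geq2$ and $2g-2+k+2l>0$, there is a canonical class $[\cY]^{\vir}\in H_{d-e}(\cY;\Q)$ with the following properties.
\begin{enumerate}[(i)]
\item On the open set where $H^0(S)=0$ and there are no Ramond boundary nodes or contracted boundaries, it is Poincar\'e dual to the Euler class of $\cW$.
\item If $g=0$, it is dual to the Euler class of $\cW$ relative to any section that is positive at all Ramond boundary nodes and contracted boundaries. Such sections exist.
\end{enumerate}
\end{thm}

The condition in (ii) is the positivity boundary condition of \cite{BCT2,TZ2}. Using the cotangent lines $\mathbb L_i$ at the internal markings, we obtain intersection numbers in all genera:
\[
\big\langle\tau^{a_1}_{d_1}\cdots\tau^{a_l}_{d_l}\,\sigma^{b_1}\cdots\sigma^{b_k}\big\rangle_g:=\int_{[\cY]^{\vir}}\prod_i c_1(\mathbb L_i)^{d_i}.
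\]

Theorem \ref{thm:A} applies at all levels, but Theorem \ref{thm:B} does not treat the levels below the top. These exist for $r\ge4$ and then include the theory of \cite{BCT2}. We also do not compare our numbers with those of \cite{TZ3}, and we do not prove the wave function conjecture of \cite{BCT3}.

\subsection{Related works}

Orienting real Cauchy--Riemann operators from boundary data is a standard method \cite[Chapter 8]{FOOO}. For its use over moduli of real curves, see \cite{Cre,GZ}. For $r=2$, the all-genus orientation of the moduli space and the pairing of contracted boundaries with opposite gradings are due to Solomon and Tessler; see \cite{Tes}. Point insertion is from \cite{TZ1}. The nonlinear map in Section \ref{sec:vir} is a real version of the one proposed by Witten \cite{Wit} and developed by Mochizuki \cite{Moc}. To handle the boundary of the moduli space, we relax the matching conditions at real nodes to inequalities, which makes the domain of this map an orbifold without boundary.

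\subsection{Plan of the paper}

Section \ref{sec:obj} recalls the moduli spaces, and Section \ref{sec:bundles} sets up the tangent bundle and the Witten complex. Theorem \ref{thm:A} is proved in Section \ref{sec:or}. Section \ref{sec:glue} constructs $\cY$, and Section \ref{sec:vir} proves Theorem \ref{thm:B}.

\section{Graded $r$-spin surfaces and their moduli}\label{sec:obj}

\subsection{Graded surfaces}

We follow \cite[Section 2]{TZ1}. A surface is a stable marked curve $C$ with an antiholomorphic involution $\phi$ and a preferred half $\Sigma$. Its genus is that of $C$. We allow $\Sigma$ to be disconnected and to have closed components. A subscript $+$ denotes invariants under the involution.

We always push $S$ and $J$ forward to the coarse curve. If $C$ is smooth, with internal markings $z_i$ and boundary markings $x_j$, then
\[
S^{\otimes r}\cong\omega_C\Big(-\sum a_i([z_i]+[\bar z_i])-\sum b_j[x_j]\Big),\qquad J=\omega_C\otimes S^{-1},
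\]
with $0\le a_i,b_j\le r-1$. A \emph{grading} orients the real line bundle $S_+$ on $\partial\Sigma\setminus\{x_j\}$ so that the $r$th power of a positive vector is positive on the boundary direction. It also orients $J_+$. A boundary marking is \emph{illegal} if the grading extends across it, and \emph{legal} otherwise. Illegal twists are even, and legal twists are congruent to $r$ modulo $2$.

\subsection{The moduli space}\label{subsec:local}

We use the following result of \cite[Section 2.2]{TZ1}. Connected stable graded $r$-spin surfaces of genus $g$ with given twists form a compact orbifold with corners $\M$ of dimension $3g-3+k+2l$, with a universal curve, spin structure and grading. By construction, its charts are orthants in real loci of charts of the moduli space of closed $r$-spin curves. So each chart carries the restriction of a holomorphic family with flat sheaves $S$ and $J$, which are invertible except at Neveu--Schwarz nodes.

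Each node has a smoothing parameter $s$, and we put $t=s^r$. The parameter is complex for internal nodes and satisfies $s\ge0$ for real nodes. There are three local models at real nodes.

\smallskip
\noindent\textbf{(NS)} \emph{Neveu--Schwarz boundary node.} Here $xy=-t$, the involution conjugates $x$ and $y$, and $\Sigma=\{\im x\ge0,\ \im y\ge0\}$. The half-node on the $x$-branch is illegal of twist $2c$, and the other is legal of twist $r-2-2c$. Put $\mu=2c+1$. The sheaf $S$ has real generators with
\[
v_1^r=x^{2c}dx,\qquad v_2^r=y^{r-2-2c}dy,\qquad v_1=s^\mu y^{-1}v_2 .
\]
The sheaf $J$ is generated by $\theta_1=dx/v_1$ and $\theta_2=-dy/v_2$, with relations
\begin{equation}\label{eq:rel}
x\theta_2=s^\mu\theta_1,\qquad y\theta_1=-s^{r-\mu}\theta_2 .
\end{equation}
Both $v_1$ and $\theta_1$ are positive on the two boundary arcs.

\smallskip
\noindent\textbf{(R)} \emph{Ramond boundary node} (only for $r$ odd). The coordinates are as above. The sheaf $S$ has a real frame $v$ with $v^r=dx/x=-dy/y$. The frame $\theta=v^{r-1}$ of $J$ is positive on both arcs. Both half-nodes are illegal of twist $r-1$.

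\smallskip
\noindent\textbf{(CB)} \emph{Contracted boundary.} Here $xy=t$, $\phi(x,y)=(\bar y,\bar x)$ and $\Sigma=\{|x|\ge|y|\}$. The boundary direction is $-ix\partial_x$. The sheaf $S$ has a positive frame $v$ with $v^r=i\,dx/x$, and $\theta=v^{r-1}$ is a positive frame of $J$. The half-node $q$ in $\Sigma$ is an internal point of twist $r-1$.

\smallskip
Read backwards, these formulas rebuild the family from the normalized surface by plumbing. In (NS) and (R), reality and the grading fix the $r$th roots, so there is no choice. In (CB) there are $r$ choices of $v$.

For a normalization $\nu:\widehat C\to C$ at a node, we mark objects on $\widehat C$ with a hat. We give all Ramond half-nodes twist $r-1$, so that $\widehat J=\nu^*J$ at a Ramond node and $J=\nu_*\widehat J$ at a Neveu--Schwarz node. Values of sections at real Ramond nodes are expressed in the frames $v$ and $\theta$.

\section{Associated vector bundles}\label{sec:bundles}

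\subsection{The tangent bundle}

Let $T=\omega_{C,\log}^{-1}$. By stability $H^0(T)=0$, and $H^1(T)_+$ is the logarithmic tangent space of $\M$. Its orientations correspond to those of $T\M$ by replacing $s\partial_s$ with $\partial_s$.

If $T\subset T'$ has torsion quotient, there is a connecting map $\delta:H^0(T'/T)_+\to H^1(T)_+$. We fix the sign of the Kodaira--Spencer isomorphism so that $\delta$ of a tangent vector at a marking moves the marking along that vector. At a node, regluing by the flow of $x\partial_x$ rescales $t$, and
\begin{equation}\label{eq:KS}
\delta\big(x\partial_x\text{ on the $x$-branch},\ 0\text{ on the $y$-branch}\big)=t\partial_t .
\end{equation}
To check the sign, take the four points $0,t,1,\infty$. The field $x\partial_x$ shows that the left side of \eqref{eq:KS} is opposite to the motion of the point $1$ along $\partial_x$, and that motion decreases $t$.

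\subsection{The Witten complex}

An orientation of a linear map $L:V_0\to V_1$ is a pair $(o_0,o_1)$ of orientations of $V_0$ and $V_1$, up to reversing both. We identify it with such a pair for the kernel and cokernel by writing
\[
o_0=o_{\ker}\wedge o',\qquad o_1=o_{\mathrm{coker}}\wedge Lo'.
\]
This rule is unaffected by adding an isomorphism as a last summand. It is therefore continuous under quasi-isomorphisms of two-term complexes of bundles, and it commutes with transposition.

Throughout, $E$ denotes an invariant effective divisor, supported at nonreal nonspecial points, with $H^1(J(E))=0$. Locally on $\M$, the complex $\cW$ is represented by
\begin{equation}\label{eq:AE}
A_E:=H^0(J(E))_+\longrightarrow P_E:=H^0(J(E)|_E)_+ .
\end{equation}
Restriction to $\Sigma$ makes $P_E$ a complex vector space, so orienting $\cW$ is the same as orienting $A_E$. For $E\le E'$ the quotient $A_{E'}/A_E$ is complex, so this identification does not depend on $E$.

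\section{Orientation: constructions and properties}\label{sec:or}

\subsection{Positive maps}

\begin{lemma}\label{lem:SW}
Let $N$ be a torsion-free sheaf of rank one on $C$ with an involution. Suppose that $N$ is invertible near the real locus $C^\phi$ and that $N_+$ is oriented over $C^\phi$. Then for some $E$ with $H^1(N(E))=0$, there is an invariant section of $N(E)$ that is positive on $C^\phi$ and nonzero on each irreducible component.
\end{lemma}

\begin{proof}
Choose $E_0$ meeting every irreducible component, so that $C\setminus E_0$ is affine. Its invariant regular functions separate real points, so they are dense in $C^0(C^\phi,\R)$ by Stone--Weierstrass. Invariant sections of $N$ over $C\setminus E_0$ span each real fiber, so they are dense among continuous sections of $N_+$. Approximate a positive continuous section, perturb it to be nonzero on each component, and take $E=mE_0$ with $m$ large.
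\end{proof}

Suppose that $\Sigma$ has no boundary nodes, and let
\[
N=\mathcal Hom(T,J)\Big(-\sum_{x_j\text{ illegal}}[x_j]\Big).
\]
Away from the markings, orient $N_+$ by the maps that take the boundary direction to the grading. This orientation extends over $C^\phi$. At a legal marking, the orientations of $T_+$ and $J_+$ both flip. At an illegal marking, only that of $T_+$ flips, and the twist compensates. At a contracted boundary, the positive map is $-ix\partial_x\mapsto\theta$.

\begin{definition}
A \emph{positive map} $f:T\to J(E)$ is an invariant section of $N(E)$ that is positive on $C^\phi$ and nonzero on each irreducible component.
\end{definition}

Such a map is injective. Let $Q_+$ be the space of invariant sections of its cokernel. Then
\begin{equation}\label{eq:Q}
Q_+=\bigoplus_{x_j\text{ illegal}}(J_{x_j})_+\ \oplus\ Q^c ,
\end{equation}
where $Q^c$ is supported in the interior of $\Sigma$ and is a complex vector space. The grading and the order of the illegal markings thus orient $Q_+$. The long exact sequence of $f$ is
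\begin{equation}\label{eq:main}
0\longrightarrow A_E\longrightarrow Q_+\stackrel{\delta}{\longrightarrow}H^1(T)_+\longrightarrow0 .
\end{equation}
Any splitting identifies $H^1(T)_+\oplus A_E$ with $Q_+$. This gives an orientation $o$ of $T\M\oplus\cW$ at $\Sigma$.

\begin{lemma}
The orientation $o$ is independent of $E$ and $f$, and it extends uniquely to a continuous orientation over $\M$.
\end{lemma}

\begin{proof}
Enlarging $E$ enlarges $A_E$ and $Q_+$ by the same complex quotient, so it does not change $o$. Once $H^1(N(E))=0$, the map $f$ extends to nearby fibers, where it is still positive. It is injective on each fiber, so its cokernel is flat over the base. Thus \eqref{eq:Q} and \eqref{eq:main} hold as statements about bundles, and $f$ defines a continuous orientation near $\Sigma$.

It therefore suffices to prove independence of $f$ for $\Sigma$ smooth and connected. If $\partial\Sigma\ne\emptyset$, the positive maps with given $E$ form a convex set, over which the same continuity argument applies. If $\Sigma$ is closed, \eqref{eq:main} is complex linear and $o$ is the complex orientation.

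The construction is invariant under isomorphisms, so it defines $o$ on the complement of the facets with a boundary node. In each chart this complement is connected and dense, so $o$ extends uniquely.
\end{proof}

\subsection{Properties of the orientation}

When a node is normalized, we place the new illegal points first in the order.

\begin{thm}\label{thm:or}
The orientation $o$ has the following properties.
\begin{enumerate}[(i)]
\item It is invariant under relabeling, and changing the order of the illegal markings multiplies it by the sign of the permutation. It is multiplicative under disjoint union, and is the complex orientation for closed surfaces.
\item Suppose that the first illegal marking, or an internal marking, has twist $0$ and can be forgotten. Then $o$ is the boundary orientation (respectively, the complex orientation) of the fiber of the forgetful map, followed by the pullback of $o$.
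\item At an internal node, $o$ agrees with $\widehat o$, where the normal line and $\widehat A_E/A_E$ carry their complex orientations.
\item Suppose that $\Sigma$ has a single node, which is real, and let $\mathbf n$ be the outward normal to $\partial\M$. Then
\[
o=\mathbf n\wedge o',
\]
where the orientation $o'$ of $H^1(\widehat T)_+\oplus A_E$ is given as follows.
\begin{itemize}
\item In case \textup{(NS)}, $A_E=\widehat A_E$ and $o'=\widehat o$.
\item In case \textup{(R)}, with half-nodes $n_1,n_2$ in this order, $\widehat o=w\wedge o'$ for $w\in\widehat A_E$ with $w(n_1)>w(n_2)$.
\item In case \textup{(CB)}, $\widehat o=w\wedge o'$ for $w\in\widehat A_E$ with $\im w(q)>0$.
\end{itemize}
\end{enumerate}
\end{thm}

\begin{proof}
Item (i) is immediate from \eqref{eq:Q} and \eqref{eq:main}. For (ii), restrict to $T$ a positive map for the surface with the marking forgotten. This adds to $Q_+$ the tangent line at the marking, with its natural orientation, and $\delta$ sends this line to the motion of the marking.

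For the other items, put $\ell=H^0(\nu_*\widehat T/T)_+$. It is the kernel of $H^1(T)_+\to H^1(\widehat T)_+$, and \eqref{eq:KS} identifies it with the normal line.

For (iii), apply Lemma \ref{lem:SW} to $N$ times the ideal of the node and its conjugate. The resulting $f$ maps $\nu_*\widehat T$ into $J(E)$ and induces a positive map on $\widehat C$. Thus the complex line $\ell$ lies in $Q_+$, and $Q_+/\ell\subset\widehat Q_+$ has the complex quotient $\widehat A_E/A_E$. Comparing the two sequences \eqref{eq:main} gives the claim.

\smallskip
\emph{Cases \textup{(NS)} and \textup{(R)}.} In case (NS), put $\gamma=x\theta_1+\theta_2$ and $\kappa=s^\mu$. In case (R), put $\theta_1=\theta$, $\gamma=(x-y)\theta$ and $\kappa=t$, with $n_1$ on the $x$-branch. In both cases, for $t>0$,
\[
\gamma=\frac{x^2+\kappa}{x}\,\theta_1 .
\]
Let $J'\subset J$ be the subsheaf generated by $\gamma$ near the node and equal to $J$ elsewhere. It is invertible. By \eqref{eq:rel} in case (NS), and by $xy=-t$ in case (R), the quotient $J/J'$ is free over the base with basis $\theta_1,x\theta_1$, and it is annihilated by $x^2+\kappa$. For $t>0$, its invariant part is the complex line at $x=i\sqrt\kappa$. There the basis evaluates to $1,i\sqrt\kappa$, so it is positively oriented.

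On both boundary arcs, $\gamma$ has the sign of $x$, as does the generator $x\partial_x$ of $T$. So the orientation of $N_+$ extends over the node if $J$ is replaced by $J'$. Lemma \ref{lem:SW} gives a map $f:T\to J'(E)\subset J(E)$ on the nodal curve, which extends to positive maps on the nearby smooth curves. It also induces a positive map on $\widehat C$. By flatness, $o$ at the nodal curve is computed from \eqref{eq:main}, with $Q_+$ oriented by
\[
\theta_1\wedge x\theta_1\wedge o''=(-x\theta_1)\wedge\theta_1\wedge o''.
\]
Here $o''$ orients the part of $Q_+$ supported away from the node.

The map $f$ embeds $\ell$ in $Q_+$, and sends the generator in \eqref{eq:KS} to a positive multiple of $x\theta_1$. Hence $\delta(-x\theta_1)$ points outward. Dividing \eqref{eq:main} by $\ell$, we find $o=\mathbf n\wedge o'$, where $o'$ is induced by the orientation $\theta_1\wedge o''$ of $Q_+/\ell$.

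In case (NS), we have $Q_+/\ell=\widehat Q_+$ as oriented spaces, so $o'=\widehat o$. In case (R), let $\epsilon_1,\epsilon_2\in\widehat Q_+$ be the positive generators at $n_1,n_2$. The inclusion $Q_+/\ell\subset\widehat Q_+$ sends $\theta_1$ to $\epsilon_1+\epsilon_2$, and $w$ is a positive multiple of $\epsilon_1$ modulo $Q_+/\ell$. Since $\epsilon_1\wedge\epsilon_2=\epsilon_1\wedge(\epsilon_1+\epsilon_2)$, we get $\widehat o=w\wedge o'$.

\smallskip
\emph{Case \textup{(CB)}.} A positive map $f$ is an isomorphism at the node, so $Q_+=\widehat Q_+$. Scale it so that $f(-ix\partial_x)=\theta$ at $q$, and take $w(q)=i$. The meromorphic vector field $f^{-1}w$ on $\widehat C$ equals $x\partial_x$ at $q$ and $y\partial_y$ at $\bar q$. Its classes at the node and at the zeros of $f$ have sum zero in $H^1(T)$. By \eqref{eq:KS}, the image of $w$ in $Q_+$ therefore has $\delta(w)=-2t\partial_t$, which points outward. The claim follows from \eqref{eq:main}.
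\end{proof}

\begin{cor}\label{cor:BCT}
For disks with legal boundary markings of twist $r-2$, the orientation $o$ is that of \cite[Theorem 5.2]{BCT1}.
\end{cor}

\begin{proof}
Theorem \ref{thm:or} gives the three properties listed in that theorem. By \cite[Lemma 5.16 and Remark 5.17]{BCT1}, these determine the orientations up to the sign $(-1)^{k-1}$, which is fixed on $\M_{0,2,\{1\}}$ as follows. The positive motion of $x_2$, followed by a section that is positive on the arc from $x_1$ to $x_2$, must be a positive basis.

Take the upper half-plane with coordinate $\zeta$ and $(x_1,x_2,z)=(0,\infty,i)$. Then $J\cong T_C(-[x_1]-[x_2])$ compatibly with positivity. So we may take $E=0$, with $Q_+=T_z\Sigma=\C$. The section $\zeta\partial_\zeta$ is positive on the arc and maps to $i\in Q_+$. The field $\zeta^2\partial_\zeta$ shows that $\delta(1)$ is the positive motion of $x_2$. The basis $(1,i)$ is positive, as required.
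\end{proof}

This completes the proof of Theorem \ref{thm:A}.

\begin{rmk}\label{rmk:nonor}
Let $r$ be odd. Take the cylinder $\{0\le\im\zeta\le h\}/\mathbb Z$ with one marking $z=ih/2$ of twist $0$, and with $S$ generated by a real frame $v$ satisfying $v^r=d\zeta$. The map $\zeta\mapsto ih-\zeta$, $v\mapsto-v$ is an automorphism of the graded surface. It acts on the moduli $(h,\im z)$ by a reflection. So $\M$ is not orientable, and by Theorem \ref{thm:A} neither is $\cW$.
\end{rmk}

\section{The glued moduli space}\label{sec:glue}

Fix $g$, $\vec a$ and legal twists $\vec b$, with $2g-2+k+2l>0$. From now on, $c$ denotes an integer with $0\le 2c\le r-2$. The following is the top-level case of the point insertion construction of \cite{TZ1}, written for arbitrary genus.

\begin{definition}
A \emph{linked surface} is a stable graded surface without illegal markings or closed connected components. It has $k+l$ labeled markings with twists $\vec b,\vec a$. Its other markings are unlabeled and are paired by \emph{links}, each joining an internal point of twist $c$ to a boundary point of twist $r-2-2c$. We require that:
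\begin{enumerate}[(1)]
\item the links connect the components, whose genera satisfy $\sum(g_i-1)+\#\text{links}=g-1$;
\item no component is a disk with exactly one internal and one boundary marking, both unlabeled.
\end{enumerate}
\end{definition}

Let $\Ml$ be the moduli space of linked surfaces. Its dimension and the virtual rank of $\cW$ are given by \eqref{eq:de}. If the components have $m_i$ markings, then $\sum(2g_i-2+m_i)=2g-2+k+l$. The terms are nonnegative, and a component with zero term has positive-dimensional moduli or carries a labeled marking. So only finitely many types occur, and $\Ml$ is compact. We orient $T\Ml\oplus\cW$ by
\begin{equation}\label{eq:sign}
(-1)^{\#\text{links}}\,o .
\end{equation}

Let $\Delta_c$ be the disk with an internal marking of twist $c$ and a legal marking of twist $r-2-2c$. On it $T$ and $J$ both have degree $-1$, so there is a positive isomorphism between them. Hence its moduli space is a point, $\cW=0$, and $o=+1$.

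Call a contracted boundary \emph{exceptional} if its connected component has genus zero, and \emph{ordinary} otherwise.

\begin{definition}
The \emph{core} of a linked surface is obtained in three steps.
\begin{enumerate}[(1)]
\item Normalize every node of type (NS), and link its two half-nodes.
\item Delete every component $\Delta_c$ whose two markings are now both linked, and link their two partners to each other.
\item At each ordinary contracted boundary, forget the sign of $v$ if $r$ is even, and forget the choice of $v$ entirely if $r$ is odd.
\end{enumerate}
Let $\cY$ be the groupoid of cores.
\end{definition}

In step (2), the boundary point of a deleted disk is a half-node, by condition (2) of the previous definition. So each illegal point of a core has some twist $2c$ and is linked to a legal point of twist $r-2-2c$.

\begin{prop}\label{prop:Y}
The groupoid $\cY$ is a compact separated orbispace. Near a core $\Theta$, it is the quotient by $\Aut\Theta$ of
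\begin{equation}\label{eq:chart}
U=U'\times\prod_n B_n .
\end{equation}
Here $U'$ is a ball, $n$ runs over the real nodes of $\Theta$, and $B_n$ is a union of half-open intervals, called \emph{pages}, joined at $0$. There is one page at a node of type \textup{(R)} or an exceptional contracted boundary. At an ordinary contracted boundary there are two pages if $r$ is even and $r$ pages if $r$ is odd. The bundles $\mathbb L_i$ descend to $\cY$.
\end{prop}

\begin{proof}
The linked surfaces with core $\Theta$ are obtained by making two kinds of choices. At each ordinary contracted boundary, we restore $v$. At each illegal point, we either glue the point to its partner, or glue it to a copy of $\Delta_c$ whose internal point is linked to the partner.

Choose $\Aut\Theta$-equivariant local coordinates at the special points over the deformation space of $\Theta$, and plumb as in Section \ref{subsec:local}. Each set of choices gives a chart of $\Ml$, which is an orthant in the real smoothing parameters. Passing to cores identifies these orthants along their faces. The two half-lines at an illegal point form a line, which we include in $U'$. This gives \eqref{eq:chart}.

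An isomorphism between cores in two such charts extends uniquely to a neighborhood in each orthant, because the orthants are charts of $\Ml$. By uniqueness, the extensions agree on common faces. So the charts define an \'etale groupoid of the stated local form. The identifications are finite-to-one and take place along closed faces, so the coarse space is compact and Hausdorff. Passing to the core does not change a neighborhood of a labeled marking, which proves the last claim.
\end{proof}

\section{The virtual class}\label{sec:vir}

\subsection{A finite-dimensional model}

For a core $\Theta$, let $\widetilde\Sigma$ be its preferred half, normalized at all real nodes. Pull $S$ and $J$ back to $\widetilde\Sigma$. Sections over $\widetilde\Sigma$ are always understood to be real along the boundary. For a section $w$ of $J$ and an $S$-valued $(0,1)$-form $\lambda$, put
\[
\langle w,\lambda\rangle=\im\int_{\widetilde\Sigma}\lambda\wedge w .
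\]

Consider a complex orbibundle $V$ on $\cY$, together with a continuous family of real-linear maps $\lambda$ from $V_\Theta$ to continuous $S$-valued $(0,1)$-forms on $\widetilde\Sigma$. We require the support of the family to be a compact set of interior nonspecial points. We also require, at every $\Theta$:
\begin{equation}\label{eq:T}
\text{no nonzero holomorphic section $w$ of $J$ on $\widetilde\Sigma$ has }\langle w,\lambda(V_\Theta)\rangle=0 .
\end{equation}
Existence is shown after Lemma \ref{lem:Z}. Let
\[
\widetilde Z_\Theta=\{(u,\beta):\ \beta\in V_\Theta,\ u\text{ a continuous section of $S$ on }\widetilde\Sigma,\ \dbar u=\lambda(\beta)\}.
\]
Write $\alpha_q\in\C$ for the value of $u$ at a contracted boundary, and $\alpha_1,\alpha_2\in\R$ for its values on the $x$- and $y$-branches of a node of type (R).

Apply Stokes' theorem to $u^r$. The integral along the boundary is real, and the residues at internal nodes cancel. The remaining residues give
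\begin{equation}\label{eq:energy}
r\,\langle u^{r-1},\lambda(\beta)\rangle=2\pi\sum_{\mathrm{CB}}\im\alpha_q^r+\pi\sum_{\mathrm R}(\alpha_2^r-\alpha_1^r).
\end{equation}
In the same way, for $w$ holomorphic on $\widetilde\Sigma$,
\begin{equation}\label{eq:lin}
\langle w,\lambda(\beta)\rangle=2\pi\sum_{\mathrm{CB}}\im\big(w(q)\alpha_q\big)+\pi\sum_{\mathrm R}\big(w(n_2)\alpha_2-w(n_1)\alpha_1\big).
\end{equation}

\begin{definition}
Let $\cZ\to\cY$ be the space of triples $(\Theta,u,\beta)$ with $(u,\beta)\in\widetilde Z_\Theta$ satisfying:
\begin{enumerate}[(a)]
\item $\alpha_2\ge\alpha_1$ at each node of type (R);
\item $\im\alpha_q\ge0$ at each exceptional contracted boundary;
\item $\im\alpha_q=0$ at each ordinary contracted boundary, if $r$ is even;
\item $\im\alpha_q^r\ge0$ at each ordinary contracted boundary, if $r$ is odd.
\end{enumerate}
Sections $u$ converge if they converge uniformly on compact sets of nonspecial points.
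\end{definition}

Conditions (c) and (d) do not involve the data forgotten in the core. Condition (a) is unchanged when the branches are exchanged, since this replaces $v$ by $-v$.

\begin{lemma}\label{lem:Z}
Condition \eqref{eq:T} is open in $\Theta$. Over a small chart \eqref{eq:chart} on which it holds, $\cZ$ is homeomorphic to $U'\times\prod_nK_n\times\R^M$ for some $M$, with each $K_n$ homeomorphic to $\R^2$. Thus $\cZ$ is a topological orbifold without boundary, of dimension $d-e+\rk_\R V$.
\end{lemma}

\begin{proof}
Let the chart be centered at $\Theta_0$, which has $p$ real nodes and satisfies \eqref{eq:T}. Fix small disks about the special points of $\Theta_0$ that avoid the support of $\lambda$ throughout the chart. Give $\widetilde Z_\Theta$ the norm $|\beta|+\sup|u|$, where the supremum is taken outside the disks of half the radius.

\smallskip
\emph{Step 1: if $\Theta_m\to\Theta$, a bounded sequence in $\widetilde Z_{\Theta_m}$ has a subsequence converging to an element of $\widetilde Z_\Theta$, with convergence of norms.} In a disk containing a marking, or a point inserted near an illegal point, $u$ is a holomorphic multiple of a frame of $S$. The maximum principle bounds it there. On a neck, the Laurent expansion gives
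\[
u=g(x)v_1+h(y)v_2
\]
with $g,h$ holomorphic on disks. In the Ramond case we take $v_1=v_2=v$ and $h(0)=0$. Cauchy's estimates bound $g$ and $h$ in terms of $u$ at the two ends of the neck. So the $u_m$ are bounded on compact sets of nonspecial points, and they are equicontinuous there because $\dbar u_m$ is bounded. The same expansions show that the limit extends over the special points, with matching values at internal Ramond nodes.

\smallskip
\emph{Step 2: coordinates.} Extend the node values $\alpha$ over the chart as the constant Laurent coefficients of $u/v$ on fixed circles in the branches. At a contracted boundary, use the same frame on the $x$-branch for all pages. The values at an unsmoothed node lie in a real plane. At a smoothed node they lie in a line: we have $\alpha_1=\alpha_2$ in case (R), and $u/v$ has real average in case (CB), for the frame $v$ of the given page.

By \eqref{eq:T}, Serre duality and Riemann--Roch, the $2p$ node values are independent on $\widetilde Z_{\Theta_0}$, and their common kernel has dimension $M=\rk_\R V-e-p$. Choose $M$ further functionals that are coordinates on this kernel, among components of $\beta$ and point values of $u$. Extend them over the chart.

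Suppose that $\Theta$ has $p'$ real nodes. Together, the functionals map $\widetilde Z_\Theta$ to a space of dimension $p+p'+M$. This map is injective for $\Theta$ near $\Theta_0$, since otherwise Step 1 would give a nonzero element of the kernel at $\Theta_0$. By Riemann--Roch,
\[
\dim\widetilde Z_\Theta\ge\rk_\R V-e+p'=p+p'+M .
\]
So the map is bijective. The elements with zero values at the $p'$ nodes then form a space of the expected dimension $\rk_\R V-e-p'$, which is equivalent to \eqref{eq:T} at $\Theta$. The same compactness argument shows that the inverse map is continuous in $\Theta$.

\smallskip
\emph{Step 3: the factors $K_n$.} We have obtained the product description, with $K_n$ the set of allowed pairs of a point of $B_n$ and node values. Each page contributes a half-plane, namely the page times its line of values. In cases (a) and (b), a second half-plane is attached along this line over $0\in B_n$. In case (c), the two pages are attached to each other. In these cases $K_n\cong\R^2$.

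In case (d), number the $2r$ rays on which $\alpha^r$ is real by $\mathbb Z/2r$. Over $0$ we have $r$ sectors, joining ray $2j$ to ray $2j+1$. The $r$ pages join each ray to its opposite. Crossing a sector and then a page takes ray $2j$ to ray $2j+r+1$. Since $(r+1)/2$ is prime to $r$, the sectors and pages form a single cycle. So $K_n$ is the cone over a circle.
\end{proof}

To construct $(V,\lambda)$, we use Pardon's theorem \cite[Theorem 1.1]{Par}. It states that an orbispace with bounded isotropy and finite-dimensional coarse space carries a complex vector bundle of positive rank whose fibers are multiples of the regular representation. At a given $\Theta$, choose a finite-dimensional $\Aut\Theta$-invariant space of forms satisfying \eqref{eq:T}. It is a quotient of the fiber of a direct sum of copies of Pardon's bundle. Extend this quotient map over a chart, average it, and multiply by a cutoff function. Condition \eqref{eq:T} is open and is preserved by adding summands, so a finite direct sum of such data works over all of $\cY$.

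\subsection{The orientation of $\cZ$}

For a linked surface, let $D\subset\widetilde Z_\Theta$ be the subspace on which $\alpha_1=\alpha_2$ and $\im\alpha_q=0$ at all real nodes of the core. Its elements are sections on the nodal curve itself. By Lemma \ref{lem:Z}, $D$ is a vector bundle on $\Ml$. The projection $D\to V$ has kernel $H^0(S)_+$ and cokernel $H^1(S)_+$.

For $E$ reduced and $w\in A_E$, Stokes' theorem gives
\[
\langle w,\lambda(\beta)\rangle=-2\pi\operatorname{Re}\sum_{z\in E\cap\Sigma}\operatorname{Res}_z(uw).
\]
The two sides of this identity define a continuous chain map
\begin{equation}\label{eq:serre}
[A_E\to P_E]\longrightarrow[V^\vee\to D^\vee].
\end{equation}
It induces Serre duality on cohomology, so it is a quasi-isomorphism. Since $V$ is complex, an orientation of $\cW$ gives one of $D$. Thus \eqref{eq:sign} orients the total space of $D$. Over the interior of $\Ml$, this total space is an open subset $\cZ^\circ$ of $\cZ$.

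\begin{prop}\label{prop:orZ}
The orientation of $\cZ^\circ$ extends uniquely to $\cZ$.
\end{prop}

\begin{proof}
In a chart of Lemma \ref{lem:Z}, the components of $\cZ^\circ$ are indexed by a choice of side at each illegal point and a choice of page at each real node. We must show that their orientations come from a single orientation of the chart. It suffices to compare components that differ in one choice. We may do so near a core that has only this one illegal point or node.

\emph{An illegal point.} The two linked surfaces with this core have normalizations $\widehat\Sigma$ and $\widehat\Sigma\sqcup\Delta_c$. Their groups $H^i(J)_+$ are the same, and $\Delta_c$ has orientation $+1$. By Theorem \ref{thm:or}(iv), the orientation $o$ equals $\mathbf n\wedge\widehat o$ on both sides. The numbers of links differ by one, so \eqref{eq:sign} induces opposite boundary orientations, as required.

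\emph{An ordinary contracted boundary, $r$ even.} The two pages differ by $v\mapsto-v$, hence by $\theta\mapsto-\theta$. This leaves $\widehat o$ unchanged and reverses $w$ in Theorem \ref{thm:or}(iv). The boundary orientations are again opposite.

\emph{An ordinary contracted boundary, $r$ odd.} Let $v$ vary over a circle in the fiber $S_q$. For each $v$, glue the fibers of $S$ at $q$ and $\bar q$ so that $v$ is real, and glue those of $J$ so that $\theta=(i\,dx/x)/v$ is real. Put
\[
D_v=\{(u,\beta)\in\widetilde Z_\Theta:\ u(q)\in\R v\}.
\]
The formula for $o'$ in Theorem \ref{thm:or}(iv) and the map \eqref{eq:serre} make sense for every $v$ and are continuous in $v$. They orient $H^1(\widehat T)_+\oplus D_v$. By continuity, these orientations all come from one orientation of $H^1(\widehat T)_+\oplus\widetilde Z_\Theta$ through the coorientation $iv$.

For the $r$ vectors with $v^r=i\,dx/x$, these are the boundary orientations of the pages, up to the common sign in \eqref{eq:sign}. Since $r$ is odd, the region $\im\alpha_q^r\ge0$ lies on the side of $iv$ along both rays of $\R v$. So one orientation of this region induces, on each page, the opposite of its boundary orientation.

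The remaining nodes have a single page, and there is nothing to compare. Every chart meets $\cZ^\circ$, so the local extensions are unique. They are therefore invariant under automorphisms and agree on overlaps.
\end{proof}

\subsection{The Witten map}

Choose a metric on $V$. For $(u,\beta)\in\widetilde Z_\Theta$, define $\sigma(u)\in V_\Theta$ by
\[
\sigma(u)\cdot\beta'=\langle u^{r-1},\lambda(\beta')\rangle\qquad\text{for all }\beta'\in V_\Theta .
\]
Let $\cZ_1\subset\cZ$ be the open set where $|\beta|<1$. For $\eta>0$, define a section of the pullback of $V$ to $\cZ_1$ by
\[
F(u,\beta)=\beta+\eta\,\sigma(u).
\]

\begin{lemma}\label{lem:zero}
For small $\eta$, the zero set of $F$ is $\cY=\{u=0,\ \beta=0\}$.
\end{lemma}

\begin{proof}
Let $q$ be an exceptional contracted boundary. Its component of $\widetilde\Sigma$ is a tree of spheres, on which the pullback of $S$ has twist $-1$ at $q$ and nonnegative twists elsewhere. This pullback has no holomorphic sections \cite[Observation 4.1]{BCT1}. By Serre duality, the component carries holomorphic sections of $J$ with any prescribed value at $q$, and locally these can be chosen continuously in $\Theta$. Then \eqref{eq:lin} and compactness give a uniform bound $|\alpha_q|\le C_0|\beta|$.

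All other terms on the right of \eqref{eq:energy} are nonnegative, by (a), (c) and (d). Hence there is a constant $C_1$ with
\begin{equation}\label{eq:est}
\sigma(u)\cdot\beta\ge-C_1|\beta|^r\quad\text{on }\cZ .
\end{equation}
Take $\eta C_1<1$. If $F=0$, then $|\beta|^2=-\eta\,\sigma(u)\cdot\beta\le\eta C_1|\beta|^r$, which forces $\beta=0$. So $u$ is holomorphic and $\sigma(u)=0$. Applying \eqref{eq:T} to $w=u^{r-1}$ gives $u=0$.
\end{proof}

Since $\cY$ is compact, $F$ pulls the Thom class of $V$ back to a compactly supported class on the oriented orbifold $\cZ_1$.

\begin{definition}
The class $[\cY]^{\vir}\in H_{d-e}(\cY;\Q)$ is the image, under $\cZ_1\to\cY$, of the Poincar\'e dual of this class.
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Changing the metric or the small constant $\eta$ gives a homotopy of $F$ with fixed zero set. Given two pairs $(V_0,\lambda_0)$ and $(V_1,\lambda_1)$, consider $V_0\oplus V_1$ with the maps $\tau_0\lambda_0+\tau_1\lambda_1$, where $(\tau_0,\tau_1)$ runs from $(1,0)$ through $(1,1)$ to $(0,1)$. Condition \eqref{eq:T} holds along this path, and Lemma \ref{lem:Z}, Proposition \ref{prop:orZ} and Lemma \ref{lem:zero} hold with the extra parameter. At each end, the model is one of the two given models, stabilized by the identity map of a complex bundle. So the class is independent of all choices.

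On the open set in (i), $\cZ=D$ and the map $D\to V$ is injective with cokernel $\cW^\vee$. The right side of \eqref{eq:energy} vanishes there, so we may let $\eta$ decrease to $0$ without changing the zero set. At $\eta=0$, the Thom class of $V$ pulls back to the product of $e(\cW)$ and the Thom class of $D$. This proves (i).

Now let $g=0$. Then $H^0(S)=0$ everywhere, and all contracted boundaries are exceptional. Let $\xi$ be a section of $\cW$ that is positive at all real nodes of all cores. Regard it as a section of $V$ through $\xi\cdot\beta=\langle\xi,\lambda(\beta)\rangle$. By \eqref{eq:lin}, (a) and (b), we have $\xi\cdot\beta\ge0$ on $\cZ$, with equality only if $(u,\beta)\in D$. For $0\le\tau\le1$, put
\[
F_\tau=\beta+(1-\tau)\eta\,\sigma(u)+\tau\xi .
\]
At a zero of $F_\tau$, pairing with $\beta$ and using \eqref{eq:est} gives $\beta=0$. Then $\xi\cdot\beta=0$, so $u\in H^0(S)_+=0$. Thus the zero sets stay in the compact set $\cY$, and $F_1$ also computes $[\cY]^{\vir}$.

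The zeros of $F_1$ are those of $\xi$, and they avoid the cores with real nodes. Near them, $V=\cW\oplus D$ and $F_1=\xi\oplus\mathrm{id}_D$. So the class is dual to the Euler class of $\cW$ relative to $\xi$.

Finally, we show that $\xi$ exists. Positivity is open, convex and invariant under automorphisms, so it suffices to find a positive element in each fiber of $\cW$. If there were none, some nontrivial nonnegative combination of the evaluations at the real nodes would vanish on that fiber. By Serre duality and \eqref{eq:lin}, there would be a holomorphic section $u$ on $\widetilde\Sigma$ satisfying (a) and (b), with at least one strict inequality. But $\alpha_q=0$ at every contracted boundary, as in Lemma \ref{lem:zero}. Then \eqref{eq:energy} with $\beta=0$ forces $\alpha_1=\alpha_2$ at every node of type (R), a contradiction.
\end{proof}

\begin{rmk}
For $r$ even, the open set in Theorem \ref{thm:B}(i) contains every smooth surface, in every genus. Indeed, if $u\in H^0(S)_+$, then the holomorphic form $u^r$ is nonnegative along $\partial\Sigma$ and has integral zero there, so $u=0$.
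\end{rmk}

\end{document}
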